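\documentclass[a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\kq}{\mathrm{kq}}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\HZ}{H\mathbb{Z}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\bK}{\overline{\mathbf{K}}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\etop}{\eta_{\mathrm{top}}}
\newcommand{\et}{\textnormal{\'et}}

\title[Hermitian $K$-theory of fields]{The connecting homomorphism for Hermitian $K$-theory of fields: Bott periodicity and Milnor--Witt $K$-theory}
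\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over every field of characteristic different from two, the Bott element acts injectively on the homotopy groups of very effective Hermitian $K$-theory. The spectral sequence from motivic cohomology to Hermitian $K$-theory therefore breaks into independent blocks of four layers. It degenerates completely, with integral coefficients, if the field has positive characteristic or contains $\sqrt{-1}$. As an application, Milnor--Witt $K$-theory embeds into Hermitian $K$-theory in every degree. The proof uses periodicity elements on the cyclotomic tower, twisted by a quadratic refinement of the cyclotomic character.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Most computations in Hermitian $K$-theory go through long exact sequences, and their difficulty lies in the connecting homomorphisms. Huang and Xie \cite{HX} described the connecting homomorphism of the localization sequence geometrically. They deduced that the Hermitian $K$-theory of a Grassmannian over a regular scheme $S$ is a sum of copies of $K(S)$ and of the spectra $\GW^{[w]}(S)$. Formulas of this kind leave the Hermitian $K$-theory of the base to be determined, and the first case is that of a field.

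The groups $\GW^{[w]}_n(F)$ of a field also enter most applications of the theory, for instance to the homotopy groups of motivic spheres \cite{AF,RSO}. The natural way to compute them is from motivic cohomology. Let $\KQ$ be the motivic spectrum of Hermitian $K$-theory, $\kq$ its very effective cover, and $\alpha\in\pi_{8,4}\kq$ the Bott element, so that $\KQ=\kq[\alpha^{-1}]$. Bachmann \cite{Ba} constructed a filtration $(G_i)_{i\in\Z}$ of $\KQ$ with $G_0=\kq$ and $G_{i+4}=\Sigma^{8,4}G_i$. Its layers $S_i=G_i/G_{i+1}$ are
\begin{equation}\label{eq:layers}
S_0=\widetilde H\Z,\qquad S_1=\Sigma^{1,0}\HZ/2,\qquad S_2=\Sigma^{2,1}\HZ/2,\qquad S_3=\Sigma^{4,2}\HZ,
\end{equation}
where $\widetilde H\Z$ is Milnor--Witt motivic cohomology. We call $\kq/\alpha=G_0/G_4$ and its shifts the \emph{blocks}. A priori, the resulting spectral sequence may have differentials of any length. We show that no differential leaves its block. Below, $\pi_d$ is the $d$-th homotopy module, taken in all weights.

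\begin{theorem}\label{thm:main}
Let $F$ be a field of characteristic different from two.
\begin{enumerate}[leftmargin=25pt,label={\rm (\Alph*)}]
\item The connecting homomorphism
\[\partial\colon \pi_d(\kq/\alpha)(F)\to\pi_{d-1}(\Sigma^{8,4}\kq)(F)\]
is zero for every $d$. Equivalently, $\pi_d\kq(F)\to\pi_d\KQ(F)$ is injective for every $d$.
\item If $F$ has positive characteristic or contains $\sqrt{-1}$, then all the connecting homomorphisms $\pi_dS_i(F)\to\pi_{d-1}G_{i+1}(F)$ are zero. For arbitrary $F$ they are zero after inverting $2$.
\end{enumerate}
\end{theorem}

There is no finiteness hypothesis on $F$, and the groups are not completed. Put $\Kb_n(F)=K^M_n(F)/2$.

\begin{theorem}\label{thm:formula}
For all $n,w\in\Z$, the group $\GW^{[w]}_n(F)$ has a natural finite filtration whose quotients are the groups $\pi_{n-2j,-j}(\kq/\alpha)(F)$ for $j\equiv w \bmod 4$. If $F$ has positive characteristic or contains $\sqrt{-1}$, it has a natural finite filtration with the following quotients:
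\begin{enumerate}[leftmargin=25pt,label={\rm (\alph*)}]
\item $H^{2j-n}(F,\Z(j))$ for $j\le n$ and $j\equiv w\bmod 2$, except that the term $K^M_n(F)$ is replaced by $K^{MW}_n(F)$ when $j=n\equiv w\bmod 4$;
\item $\Kb_{2j+1-n}(F)$ and $\Kb_{2j+2-n}(F)$ for $j<n$ and $j\equiv w\bmod 4$.
\end{enumerate}
\end{theorem}

The cases $d=0$ and $d=1$ of the injectivity in Theorem \ref{thm:main} (A) give the following.

\begin{corollary}\label{cor:MW}
Let $F$ be a field of characteristic different from two, and let $n\in\Z$.
\begin{enumerate}[leftmargin=25pt,label={\rm (\alph*)}]
\item The symbol map $K^{MW}_n(F)\to\GW^{[n]}_n(F)$ is injective.
\item After inverting the exponential characteristic, the unit of $\KQ$ gives an exact sequence
\[0\to K^M_{n+2}(F)/24\to\pi_{1-n,-n}\mathbf 1(F)\to\GW^{[n]}_{n+1}(F).\]
\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} (A) is special to Hermitian $K$-theory. Its analogue for algebraic $K$-theory is false, since the nonzero symbol $\{-1,-1,-1,-1\}\in K^M_4(\Q)$ dies in $K_4(\Q)$. The conclusion of (B) fails for $F=\R$, by Remark \ref{rmk:real}. For the fields not covered by (B), we do not determine all the $2$-primary differentials inside a block. We also do not treat the extension problems.

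We recall the closest earlier work. The symbol map is known to be bijective for $n\le 3$, cf.\ Asok--Fasel \cite{AF}, and Schlichting--Sarwar \cite{SS} for local rings. The sequence in (b), with $\pi_1\kq$ in place of $\GW$, is due to R\"ondigs, Spitzweck and \O stv\ae r \cite{RSO}. The slices of $\KQ$ and $\kq$ and their first differentials were found in \cite{RO,ARO}. Complete calculations are available for rings of integers in number fields \cite{KRO}, and $2$-adically for $\R$ \cite{GHIR}. For algebraic $K$-theory with finite coefficients, Kahn \cite{Ka2} split the $K$-groups of non-exceptional semi-local rings into \'etale cohomology groups. Bachmann, Burklund and Xu \cite{BBX} study $p$-complete cellular motivic spectra through the absolute Galois group.

The proof transports a class of high degree, by a periodicity element $P$, to a degree so low that there is no room for a differential. The element $P$ exists only on the cyclotomic tower, and only as an eigenvector of the Galois action. Descent along this tower goes back to Tate \cite{Ta} and Kahn \cite{Ka1,Ka2}, and periodicity elements in Hermitian $K$-theory appear in \cite{BKO}. Two further points are needed here. First, the eigenvalue must be a power of the quadratic form $1+\frac{q-1}{2}\langle 1,-1\rangle$, and not of the integer $q$. Second, $p$-adic lifts do not suffice, since they miss infinitely divisible classes. We therefore construct $p$-adic lifts with prescribed Adams weights, and glue them to rational ones.

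\vspace{0.5em}
\noindent\textbf{Convention.} All fields have characteristic different from two. We work in the motivic stable homotopy category $\mathcal{SH}(k)$ of a perfect subfield $k$ of $F$. Cohomology theories are extended to essentially smooth $k$-schemes by filtered colimits.

\section{Hermitian $K$-theory of fields}

\subsection{Notation}
For $E\in\mathcal{SH}(k)$, let $E_n(F)$ be the spectrum of sections of $\mathbb{G}_m^{\wedge n}\wedge E$ over $F$. We omit $n$ when it is arbitrary. Thus
\[\pi_d\HZ_n(F)=H^{n-d}(F,\Z(n)),\qquad \pi_d\KQ_n(F)=\GW^{[n]}_{n+d}(F),\qquad \pi_d(\Sigma^{a,b}E)_n=\pi_{d-a+b}E_{n+b}.\]
Connectivity refers to the degree $d$. We write $\eta$ and $\etop$ for the motivic and topological Hopf maps, $h=\langle1,-1\rangle$, and $\rho=\{-1\}$.

We use the norm residue theorem \cite{V1,V2} in the following form: if $M$ is invertible in $F$, then
\begin{equation}\label{eq:BL}
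R\Gamma(F,\Z/M(n))\simeq\tau^{\le n}R\Gamma_{\et}(F,\Z/M(n)).
\end{equation}
In particular $\pi_d(\HZ/2)_n(F)=\tau^d\,\Kb_{n-d}(F)$ for $d\ge0$, where $\tau$ generates $H^0(k,\Z/2(1))$. The cofibre of $\tau\colon\Sigma^{0,-1}\HZ/2\to\HZ/2$ is the homotopy module $\bK$ with $\bK_n=\Kb_n$.

\subsection{The very effective filtration}
The spectrum $G_1$ is the $1$-connective cover of $\kq$ for the effective homotopy $t$-structure. The spectra $G_2,G_3,G_4$ are the very effective covers $\tilde f_1\kq,\tilde f_2\kq,\tilde f_4\kq$. These truncations respect smash products, so the $G_i$ form a tower of $\kq$-modules. The spectra $G_1,G_2,G_3,G_4$ are respectively $1$-, $1$-, $2$- and $4$-connective. The \emph{leading term} of a class in $G_i$ is its image in $S_i$.

\begin{theorem}[Bachmann {\cite[Theorems 16 and 17]{Ba}}]\label{thm:Ba}
The layers are given by \eqref{eq:layers}. The map $S_0\to\HZ$ is bijective on $\pi_d$ for $d\ne0$, and is the projection $K^{MW}_*\to K^M_*$ on $\pi_0$.
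\end{theorem}

By \cite{Mo1}, $K^{MW}_n=K^M_n\times_{\Kb_n}I^n$, where $I^n$ is the $n$-th power of the fundamental ideal. Let $\mathbf K^W$ and $\bI$ be the homotopy modules with $\mathbf K^W_n=I^n$ and $\bI_n=I^{n+1}$. Then
\begin{equation}\label{eq:square}
S_0\simeq\HZ\times_{\bK}\mathbf K^W,\qquad \operatorname{fib}(S_0\to\HZ)\simeq\bI.
\end{equation}
Let $J=f_1\kq$ be the fibre of $\kq\to s_0\kq=\HZ$. We have a cofibre sequence $G_1\to J\to\bI$.

The cofibre of the unit $\mathbf 1\to\kq$ is $1$-effective. Hence a slice admits at most one unital action of $\kq$ up to homotopy. In particular, $\kq$ acts on $S_1,S_2,S_3$ and on its own slices through $\kq\to\HZ$.

\subsection{On the two-torsion layers}
By \cite[Section 3]{ARO},
\[s_1\kq=\Sigma^{1,1}\HZ/2,\qquad s_2\kq=\Sigma^{2,2}\HZ/2\vee\Sigma^{4,2}\HZ .\]
The class $\eta$ generates $\pi_{1,1}s_1\kq$, and multiplication by $\eta$ includes $\Sigma^{1,1}s_1\kq$ as the first summand of $s_2\kq$. The connecting map $\HZ\to\Sigma s_1\kq$ is reduction modulo $2$ followed by $\Sq^2$. Let $L$ be the cofibre of $\Sigma^{4,2}\HZ\to f_1\kq/f_3\kq$. It has the two layers $\Sigma^{1,1}\HZ/2$ and $\Sigma^{2,2}\HZ/2$.

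\begin{lemma}\label{lem:two}
\begin{enumerate}[leftmargin=25pt,label={\rm (\roman*)}]
\item The map $G_1\to J\to L$ factors through $G_1/G_3$. It induces multiplication by $\tau$ on both layers.
\item The class $\etop$ lifts to an element of order two in $\pi_{1,0}G_1$ whose leading term generates $\pi_{1,0}S_1=\Z/2$.
\item Multiplication by $\eta$ lifts to $\Sigma^{1,1}G_1\to G_2$ and induces an equivalence $\Sigma^{1,1}S_1\simeq S_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A very effective spectrum has no motivic cohomology in negative weight, and none in weight zero and negative degree. This gives the factorization in (i), and maps $S_1\to\Sigma^{1,1}\HZ/2$ and $S_2\to\Sigma^{2,2}\HZ/2$. Each of these is $0$ or $\tau$.

Since $\pi_{1,0}S_0=\pi_{2,0}S_0=0$, we have $\pi_{1,0}G_1=\pi_{1,0}\kq$. The image of $\etop$ in $K_1(k)=\pi_{1,0}s_1\kgl$ is $-1$. So its image in $\pi_{1,0}s_1\kq=\Z/2$ is nonzero. This proves (ii), and shows that the first map is $\tau$.

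The class $\eta\etop\in\pi_{2,1}G_1$ comes from $G_2$, because $\pi_{2,1}S_1=0$. Its image in $\pi_{2,1}L$ is the nonzero class $\tau$ of the second layer. So the second map is $\tau$, and $\eta\etop$ has nonzero leading term in $S_2$.

Finally, $\Sigma^{-1,0}G_1$ is very effective. Hence $\eta\colon\Sigma^{1,1}G_1\to\kq$ lifts to $\tilde f_1\kq=G_2$. For weight reasons it induces a map $\Sigma^{1,1}S_1\to S_2$. This is a nonzero endomorphism of $\Sigma^{2,1}\HZ/2$, hence the identity.
\end{proof}

\begin{remark}\label{rmk:real}
The Bockstein of $\tau^3$ is a class in $H^1(\R,\Z(3))$ with reduction $\tau^2\rho$, and $\Sq^2(\tau^2\rho)=\tau\rho^3\ne0$. So $\pi_2S_0(\R)\to\pi_1G_1(\R)$ is nonzero.
\end{remark}

\section{Twisted cohomology of the cyclotomic tower}

\subsection{Hypothesis}\label{hyp}
Fix a prime $p\neq\operatorname{char}F$. From now on all spectra are localized at $p$, and $M$ denotes a power of $p$. We distinguish two cases.

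\emph{The tame case}: $p$ is odd, or $\operatorname{char}F>0$, or $\sqrt{-1}\in F$. Let $k=\Q(\sqrt{-1})$ if $p=2$ and $\operatorname{char}F=0$, and let $k$ be the prime field otherwise. Then $\operatorname{cd}_pk\le2$. Put $k_\infty=k(\mu_{p^\infty})$ and $N=2$. The group $\Gamma=\operatorname{Gal}(k_\infty/k)$ has a topological generator $\gamma$ which acts on $\mu_{p^\infty}$ by an odd integer $q>1$.

\emph{The real case}: $p=2$, $\operatorname{char}F=0$ and $\sqrt{-1}\notin F$. Let $k=\Q$, let $k_\infty$ be the maximal real subfield of $\Q(\mu_{2^\infty})$, and put $N=4$. The group $\Gamma=\operatorname{Gal}(k_\infty/k)=\Z_2^\times/\{\pm1\}$ is generated by the class $\gamma$ of $q=5$.

In both cases, $\Z_p(j)$ is trivial over $k_\infty$ for even $j$, and $\gamma$ acts on it by $q^j$. Put $F_\infty=F\otimes_kk_\infty$.

\subsection{The twisted theories}
Consider the element
\[\theta=1+\tfrac{q-1}{2}\,h\in GW(k)_{(p)}=\pi_{0,0}\mathbf 1 .\]
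It is a unit, and $\theta^j=1+\frac{q^j-1}{2}h$ for all $j\in\Z$. It acts by $q$ on $\HZ$-modules, and trivially on $\mathbf K^W$, $\bI$ and $\bK$. For an \emph{even} integer $j$, define
\[E(F;j):=\operatorname{fib}\big(\theta^j\gamma-1\colon E(F_\infty)\to E(F_\infty)\big)^\wedge_p .\]
This is the completed spectrum of homotopy fixed points of $\Z$ acting through $\theta^j\gamma$. It is exact in $E$. There are natural maps
\[E(F)\to E(F;0),\qquad E(F;j)\wedge E'(F;j')\to(E\wedge E')(F;j+j').\]
Every class of $\pi_dE(F_\infty)$ fixed by $\theta^j\gamma$ gives a class of $\pi_dE(F;j)$, in general not uniquely.

If $E$ is $c$-connective, then $E(F;j)$ is $(c-1)$-connective. If $E$ is a homotopy module, then $E(F;j)$ has homotopy only in degrees $-1,0,1$. For $\bK$ only the degrees $-1$ and $0$ occur, and $\pi_0\bK_n(F;j)=\Kb_n(F_\infty)^\Gamma$ when $p=2$. For even $i\geq0$, we write $\tau^i$ for a generator of $\pi_i\HZ_i(k;-i)=\Z_p$.

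\begin{lemma}\label{lem:basic}
\begin{enumerate}[leftmargin=25pt,label={\rm (\roman*)}]
\item The map $\pi_d(\HZ_n(F;j)/M)\to H^{n-d}_{\et}(F,\Z/M(n+j))$ is bijective for $d\ge0$ and injective for $d=-1$.
\item The cofibres of $\HZ(F)/p\to\HZ(F;0)/p$ and of $\tau^i\colon\HZ_n(F;j+i)\to\Sigma^{-i}\HZ_{n+i}(F;j)$ have no homotopy in degrees $\ge0$. The same holds for $\HZ/2$, with $\HZ/2(F)\to\HZ/2(F;0)$ as the first map.
\item If $j\ne0$, then $\pi_{-1}\HZ(F;j)\to\pi_{-1}\HZ(F;j)\otimes\Q$ is surjective.
\item The map $\pi_dS_0(F;j)\to\pi_d\HZ(F;j)$ is surjective for $d\ge0$ and bijective for $d\ge2$.
\item Let $p=2$. There is an equivalence $E(F;j)/4\simeq E(F;0)/4$, natural in $E$. For $d\ge0$, it carries the reduction of any class in $\pi_d\HZ_n(F;j)$ to a class in $H^{n-d}(F,\Z/4(n))$ which lifts to $H^{n-d}(F,\Z/8(n))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The fibre of $\gamma-1$ computes the cohomology of $\Gamma$ with coefficients in discrete $p$-primary modules. So by \eqref{eq:BL}, $\HZ_n(F;j)/M$ is a shift of
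\[R\Gamma\big(\Gamma,\tau^{\le n}R\Gamma_{\et}(F_\infty,\Z/M(n+j))\big).\]
Removing the truncation gives $R\Gamma_{\et}(F,\Z/M(n+j))$, and the cofibre of this map lies in cohomological degrees $>n$.

(ii) This follows from (i), by comparing source and target with \'etale cohomology.

(iii) This is Tate's lemma \cite{Ta}. The cokernel embeds into the coinvariants of $q^j\gamma$ on $K^M_n(F_\infty)\otimes\Q_p/\Z_p$. Every $a\in K_n^M(F_\infty)$ is fixed by some $\gamma^s$ with $s>0$. Then $(q^j\gamma)^s-1$ acts on $a\otimes\Q_p/\Z_p$ by the nonzero scalar $q^{js}-1$, hence surjectively. So the coinvariants vanish.

(iv) By \eqref{eq:square}, a class lifts if its image in $\pi_d\bK(F;j)$ lifts to $\mathbf K^W$. This image is zero if $d\ge1$ or $p$ is odd. If $d=0$ and $p=2$, it comes from $\pi_0(\HZ/2)_n(F;j)=\Kb_n(F)$. It then lifts to $I^n(F)$, whose image in $I^n(F_\infty)$ is fixed by $\theta^j\gamma$ because $\theta$ acts trivially. Injectivity for $d\ge2$ follows from $\pi_d\bI(F;j)=0$.

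(v) Since $j$ is even, $q^j\equiv1\bmod 8$. So $\theta^j-1$ is divisible by $4$, and is null on $\mathbf 1/4$. A null-homotopy gives the equivalence. On $\HZ/4$, an $\HZ$-linear null-homotopy is unique, since there is no nonzero $\HZ$-linear map $\Sigma\HZ/4\to\HZ/4$. Under (i), the equivalence is therefore the identification $\Z/4(n+j)=\Z/4(n)$ given by $\tau^j$. This is the reduction of an identification $\Z/8(n+j)=\Z/8(n)$.
\end{proof}

\subsection{Weights}
Let $\Phi$ be one of the functors $E\mapsto E(F)$ or $E\mapsto E(F;j)$. The idempotent $h/2$ splits $\pi_d\Phi(E)\otimes\Q$ into a \emph{plus part}, where $h=2$, and a \emph{minus part}, where $h=0$. An $\HZ$-module has no minus part, and $\bI$ has no plus part. So the plus part of $\kq$ is built from layers $\Sigma^{2w,w}\HZ$ with $w\ge0$ even. We call $w$ the \emph{weight} of such a layer; in the rest of the paper the word has only this meaning. The layer $S_0$ has weight $0$, the layer $S_3$ has weight $2$, and $S_1,S_2$ have no weight.

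\begin{lemma}\label{lem:weights}
The plus part of $\pi_d\Phi(G_i)\otimes\Q$ is the direct sum of the groups $\pi_d\Phi(\Sigma^{2w,w}\HZ)\otimes\Q$, where $w$ runs over the weights of the layers of $G_i$. The decomposition is compatible with the maps $G_{i+1}\to G_i$ and $E(F)\to E(F;0)$. Weights add under products.
\end{lemma}
\begin{proof}
Choose an integer $a>1$ prime to $p$. The Adams operation $\psi^a$ is a ring endomorphism of $\kgl$, and acts on the slices $\Sigma^{2w,w}\HZ$ by pairwise distinct scalars, multiplicative in $w$, cf.\ \cite{Ri}. In each degree only finitely many slices contribute to $\pi_d\Phi(\kgl)\otimes\Q$. So this group is the direct sum of their contributions, and the summands are the eigenspaces of $\psi^a$.

The forgetful map $\kq\to\kgl$ is a ring map. It sends the layer of weight $w$ to the $w$-th slice by a map of degree $1$ or $2$. Hence it is rationally injective on the plus part. Its image is fixed by the duality $\psi^{-1}$, which acts on the $w$-th slice by $(-1)^w$. So the plus part of $G_i$ is identified with the sum of the eigenspaces of the stated even weights.
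\end{proof}

The \emph{weights of a class} are those $w$ for which its component is nonzero. By connectivity, a class of degree $d$ has weights $\le d+1$.

\begin{lemma}\label{lem:correct}
Let $j\ne0$. The weight $2$ component of a class in $\pi_1\kq(F;j)$ or $\pi_1G_1(F;j)$ can be removed by adding a class from $G_3$. The weight $4$ component of a class in $\pi_3\kq(F;j)$ can be removed by adding a class from $G_4$.
\end{lemma}
\begin{proof}
In each case the component lies in a group $\pi_{-1}\HZ(F;j)\otimes\Q$. By connectivity, $\pi_1G_3(F;j)$, respectively $\pi_3G_4(F;j)$, surjects onto $\pi_{-1}\HZ(F;j)$. Apply Lemma \ref{lem:basic} (iii).
\end{proof}

\section{On the periodicity elements}

This section concerns only the base field $k$. We prove the following result.

\begin{theorem}\label{thm:PQ}
\begin{enumerate}[leftmargin=25pt,label={\rm (\Alph*)}]
\item There is a class $P\in\pi_N\kq_N(k;-N)$ of weight $0$ with leading term $\tau^N$.
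\item There is a class $Q\in\pi_4(G_3)_0(k;-2)$ of weight $2$ with leading term $\tau^2$.
\end{enumerate}
\end{theorem}

We use the following facts on Galois cohomology, cf.\ \cite{Se}. In the tame case, $H^a_{\et}(k,\Z/M(*))=0$ for $a\ge3$. In the real case, restriction $H^a_{\et}(\Q,\Z/M(*))\to H^a_{\et}(\R,\Z/M(*))$ is bijective for $a\ge3$. With coefficients $\Z/2$, it is surjective for every $a$.

\begin{lemma}\label{lem:top}
If $n\ge4$, then $\pi_{-1}\kq_n(k;j)=0$.
\end{lemma}
\begin{proof}
It suffices to show that $\theta^j\gamma-1$ is surjective on $K^{MW}_n(k_\infty)/p$. In the tame case this group is zero, since $k_\infty$ is non-real and $\operatorname{cd}_pk_\infty\le2$.

In the real case, the orderings of $k_\infty$ form a $\Gamma$-torsor. By \cite{BT} and the Hasse--Minkowski theorem, the signatures identify $K^{MW}_n(k_\infty)=I^n(k_\infty)$ with the group of locally constant functions $\Gamma\to2^n\Z$. The element $\theta$ acts trivially on it. Its reduction modulo $2$ is a coinduced module, so $\gamma-1$ is surjective.
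\end{proof}

\begin{lemma}\label{lem:first}
The image of $\tau^N\in\pi_N(S_0)_N(k;-N)$ in $\pi_{N-1}(S_1)_N(k;-N)$ is zero.
\end{lemma}
\begin{proof}
We may assume $p=2$. The cofibre of $\tau\colon S_1\to s_1\kq$ is a copy of $\bK$, and $N\ge2$. So by Lemma \ref{lem:two} (i), it suffices to show that $\Sq^2$ kills the reduction of $\tau^N$ in $\HZ/2(k;-N)$. The target group is killed by $2$, so we may check this after smashing with $\mathbf 1/4$.

By Lemma \ref{lem:basic} (v), we may then drop the twist, and $\tau^N$ becomes a class over $k$ which lifts modulo $8$. The map $\HZ/2\wedge\mathbf 1/8\to\HZ/2\wedge\mathbf 1/4$ factors through the inclusion of $\HZ/2$. So the class in question is the image of $\Sq^2(\tau^N)\in H^2(k,\Z/2(N+1))$. Now $\Sq^2(\tau^4)=0$. In the tame case $\Sq^2(\tau^2)=\tau\rho^2=0$, because $k$ is finite or contains $\sqrt{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PQ}]
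The obstruction to lifting $\tau^2\in\pi_4(S_3)_0(k;-2)$ to $G_3$ lies in
\[\pi_3(G_4)_0(k;-2)=\pi_{-1}\kq_4(k;-2),\]
which is zero by Lemma \ref{lem:top}. This gives $Q$.

Next we lift $\tau^N$ to $\kq/\alpha$. The obstructions lie in $\pi_{N-1}(S_i)_N(k;-N)$ for $i=1,2,3$. These are cohomology groups of degrees $2$, $3$ and $5$. In the tame case the first obstruction vanishes by Lemma \ref{lem:first}. The other two groups vanish by Lemma \ref{lem:basic} (i).

In the real case, an embedding $k_\infty\subset\R$ gives maps $E(\Q;-4)\to E(\R)^\wedge_2$. Write $\Psi(E)$ for the fibre. By the theorems of Suslin \cite{Su} and Karoubi \cite{Kar}, the groups $\pi_8\GW(\R)^\wedge_2$ and $\pi_8K(\R)^\wedge_2$ agree with their topological counterparts. Hence $\pi_8\GW(\R)^\wedge_2$ surjects onto
\[\pi_8K(\mathbb C)^\wedge_2=H^0(\mathbb C,\Z_2(4)).\]
Every class of $\pi_8\GW(\R)^\wedge_2=\pi_4\KQ_4(\R)^\wedge_2$ comes from $\kq$, since the layers $S_i$ with $i<0$ contribute only cohomology of negative degree. So over $\R$ there is a class $P_\R$ with leading term $\tau^4$.

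The obstruction to lifting $\tau^4$ to $\kq/\alpha$ compatibly with $P_\R$ lies in $\pi_3\Psi(G_1/G_4)_4$. By Lemma \ref{lem:basic} (i) and the facts recalled above,
\[\pi_3\Psi(S_2)_4=\pi_3\Psi(S_3)_4=0,\qquad \pi_3\Psi(S_1)_4=\ker\big(H^2(\Q,\Z/2)\to H^2(\R,\Z/2)\big).\]
So the obstruction is detected in $\pi_3(S_1)_4(\Q;-4)$, where it vanishes by Lemma \ref{lem:first}.

In both cases, the remaining obstruction lies in $\pi_{N-1}(G_4)_N(k;-N)$. This group is zero by connectivity if $N=2$, and by Lemma \ref{lem:top} if $N=4$. This gives $P$.

The components of $P$ of weight $>0$, and of $Q$ of weight $>2$, lie in cohomological degrees $\ge4$. By Lemma \ref{lem:basic} (i), the groups modulo $M$ in degrees $\ge3$ are killed by $2$. The completed groups in degrees $\geq4$ are therefore killed by $4$, and these components vanish.
\end{proof}

\section{Lifting over the cyclotomic tower}

We now solve the lifting problem in the theory $E(F;0)$, keeping control of the weights.

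\begin{theorem}\label{thm:lift}
\begin{enumerate}[leftmargin=25pt,label={\rm (\Alph*)}]
\item In the real case, every class in $\pi_d(\kq/\alpha)(F;0)$ with $d\ge4$ lifts to a class in $\pi_d\kq(F;0)$ with weights in $\{0,2\}$.
\item In the tame case, let $0\le i\le3$ and $d\ge2$, with $d\ge4$ if $i=3$. Every class in $\pi_dS_i(F;0)$ lifts to a class in $\pi_dG_i(F;0)$ which has no weight other than that of $S_i$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:low}
Let $j\ne0$ and $e\in\{0,1\}$. Every class $y\in\pi_e\HZ(F;j)$ lifts to a class of weight $0$ in $\pi_e\kq(F;j)$.
\end{lemma}
\begin{proof}
Lift $y$ to $S_0$ by Lemma \ref{lem:basic} (iv). The obstruction $o$ to lifting it to $\kq$ lies in $\pi_{e-1}G_1(F;j)$. This group is zero if $e=0$ or $p$ is odd.

Suppose $e=1$ and $p=2$. We have $\pi_0G_3(F;j)=0$. By Lemma \ref{lem:two} (i), the cofibre of $G_1/G_3\to L$ is an extension of two copies of $\bK$. Hence $\pi_0G_1(F;j)$ injects into $\pi_0L(F;j)$. The latter group is killed by $4$, so it injects into $\pi_0(L(F;j)/4)$. The image of $o$ there is the image of $y \bmod 4$ under the connecting map $\HZ\to\Sigma J\to\Sigma L$.

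By Lemma \ref{lem:basic} (v), we may drop the twist. Then $y \bmod 4$ comes from a class $y_4\in\pi_1(\HZ/4)(F)$ which lifts modulo $8$. It suffices to lift $y_4$ to $\pi_1(\kq/4)(F)$. The map
\[\pi_1(\bK\wedge\mathbf 1/8)(F)\to\pi_1(\bK\wedge\mathbf 1/4)(F)\]
is multiplication by $2$ on $\Kb_*(F)$, hence zero. So $y_4$ dies in $\bK\wedge\mathbf 1/4$, and it lifts to $S_0/4$ by \eqref{eq:square}. It lifts further to $\kq/4$, because $\pi_0(G_1/4)(F)=0$. Thus $o=0$.

A lift has weight $0$ if $e=0$. If $e=1$, we correct it by Lemma \ref{lem:correct}.
\end{proof}

\begin{lemma}\label{lem:layers}
Let $e\in\{0,1\}$, and suppose that one of the following holds:
\[0\le i\le2 \text{ and } d=Nl+e \text{ with } l\ge1;\qquad\quad i=3 \text{ and } d=Nl+4+e \text{ with } l\ge0.\]
Then every class in $\pi_dS_i(F;0)$ lifts to a class in $\pi_dG_i(F;0)$ which has no weight other than that of $S_i$.
\end{lemma}
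\begin{proof}
\emph{The layer $S_0$.} By Lemma \ref{lem:basic} (ii) and (iv), the class is $\tau^{Nl}y$ with $y\in\pi_e\HZ(F;Nl)$. Let $\tilde y$ be the lift given by Lemma \ref{lem:low}, and take $P^l\tilde y$.

\emph{The layer $S_3$.} The class is $\tau^{Nl+2}y$ with $y\in\pi_e\HZ(F;Nl+2)$. Take $QP^l\tilde y$.

\emph{The layer $S_1$.} We may assume $p=2$. We have $\pi_dS_1(F;0)=\tau^{d-1}\Kb_*(F)$, which is generated by $\tau^{d-1}$ as a $K^{MW}_*(F)$-module. So it suffices to lift $\tau^{d-1}$ over $k$.

Let $e=1$. The class $\etop$ has order two, so it is fixed by $\theta^{Nl}$. It gives a class $u\in\pi_1G_1(k;Nl)$, whose leading term is the generator of $H^0(k,\Z/2)$ by Lemma \ref{lem:two} (ii). By Lemma \ref{lem:correct} we may assume that $u$ has no weights. Take $P^lu$.

Let $e=0$. The class $\eta\in\pi_0J(k)$ is killed by $h$, so it is fixed by $\theta$. It gives a class $u\in\pi_0J(k;Nl)$. This class has no weights, since the weights of $J$ are at least $2$. As $d\ge2$, the product $P^lu$ lies in $\pi_dJ(k;0)=\pi_dG_1(k;0)$. Its image in $s_1\kq$ is $\tau^{d}$. By Lemma \ref{lem:two} (i), its leading term in $S_1$ is $\tau^{d-1}$.

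\emph{The layer $S_2$.} Multiply the lifts for $S_1$ by $\eta$, and use Lemma \ref{lem:two} (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
In the tame case $N=2$, so (B) is Lemma \ref{lem:layers}.

For (A), write $d=4l+e$ with $l\ge1$ and $0\le e\le3$. If $e\in\{0,1\}$, Lemma \ref{lem:layers} applies to all four layers in degree $d$. We subtract lifts of the leading terms in $S_0,S_1,S_2,S_3$ successively.

Let $e\in\{2,3\}$. For a $\kq$-module $E$, consider
\[P^l\colon E(F;4l)\to\Sigma^{-4l}E(F;0).\]
For $E=S_1,S_2,S_3$ and $\HZ$, this is multiplication by $\tau^{4l}$. By Lemma \ref{lem:basic} (ii), its cofibre for $E=S_1,S_2,S_3$ has no homotopy in degrees $\ge2$. So for $E=G_1/G_4$ it is surjective on $\pi_e$ and injective on $\pi_{e-1}$. For $E=S_0$ it is bijective on $\pi_e$, by Lemma \ref{lem:basic} (ii) and (iv). By the four lemma,
\[P^l\colon\pi_e(\kq/\alpha)(F;4l)\to\pi_d(\kq/\alpha)(F;0)\]
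is surjective.

Write the given class as $P^ly$. Since $G_4(F;4l)$ is $3$-connective, $y$ lifts to a class $\tilde y\in\pi_e\kq(F;4l)$. If $e=2$, its weights lie in $\{0,2\}$. If $e=3$, we arrange this by Lemma \ref{lem:correct}. Then $P^l\tilde y$ is the required lift.
\end{proof}

\section{Vanishing of the connecting homomorphism}

\subsection{From completed lifts to integral lifts}
We keep Hypothesis \ref{hyp}.

\begin{proposition}\label{prop:glue}
Let $0\le i<i'\le4$, $A=G_i/G_{i'}$ and $d\ge2$. Suppose that every class in $\pi_dA(F;0)$ lifts to a class in $\pi_dG_i(F;0)$ whose weights are weights of layers of $A$. Then $\partial\colon\pi_dA(F)\to\pi_{d-1}G_{i'}(F)$ is zero.
\end{proposition}
\begin{proof}
There is an integer $m\ge1$ such that $4m-2\le d\le4m+1$. Put $G''=\Sigma^{8m,4m}J$ if $d=4m+1$, and $G''=G_{4m}$ otherwise. Consider the cofibre sequence
\[B=G_{i'}/G''\longrightarrow E=G_i/G''\longrightarrow A.\]
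Split each copy of $S_0$ into $\bI$ and $\HZ$. Then $B$ and $E$ have finite filtrations with layers of two kinds:
\begin{enumerate}[leftmargin=25pt,label={\rm (\alph*)}]
\item $\Sigma^{a,b}\HZ$ or $\Sigma^{a,b}\HZ/2$ with $a-b\le d$;
\item $\Sigma^{a,b}\bI$ with $a-b\le d-2$.
\end{enumerate}

\emph{Step 1.} Let $D$ be the cofibre of $B(F)\to B(F;0)$. We claim that $\pi_dD$ is torsion-free. By Lemma \ref{lem:basic} (ii), a layer of kind (a) contributes to $D/p$ only in degrees $\le a-b$. For a layer of kind (b), both sides modulo $p$ have homotopy only in degrees $\le a-b+1$. So it contributes to $D/p$ only in degrees $\le a-b+2$. Hence $\pi_{d+1}(D/p)=0$, and the claim follows.

\emph{Step 2.} Let $x\in\pi_dA(F)$. We show that $x$ lifts to $\pi_dE(F)$. By assumption, its image in $\pi_dA(F;0)$ has a lift with weights in $A$. Let $x'\in\pi_dE(F;0)$ be the image of this lift. Form the homotopy pullback
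\[Z=A(F)\times_{A(F;0)}E(F;0).\]
There is a cofibre sequence $E(F)\to Z\to D$. Choose $z\in\pi_dZ$ above $(x,x')$. It suffices to show that $z$ dies in $\pi_dD$. By Step 1, we may check this rationally.

By (b), the rational homotopy of $A$ and $E$ has no minus part in degrees $\ge d$, both over $F$ and in the theory $(F;0)$. By Lemma \ref{lem:weights}, $x$ has a lift $\xi\in\pi_dE(F)\otimes\Q$ with weights in $A$. The image of $\xi$ in $\pi_dE(F;0)\otimes\Q$ equals $x'$, since both classes have weights in $A$ and have the same image in $A$. Therefore $z-\xi$ comes from $\pi_{d+1}A(F;0)\otimes\Q$ in the Mayer--Vietoris sequence of $Z$. By Lemma \ref{lem:weights} again,
\[\pi_{d+1}E(F;0)\otimes\Q\to\pi_{d+1}A(F;0)\otimes\Q\]
is surjective. So $z=\xi$ in $\pi_dZ\otimes\Q$, and $z$ dies in $\pi_dD\otimes\Q$.

\emph{Step 3.} By Step 2, $\partial x$ dies in $\pi_{d-1}B(F)$. So it is the image of some $v\in\pi_{d-1}G''(F)$. If $d\ne4m+1$, this group is zero by connectivity. If $d=4m+1$, it is a $p$-localized power of the fundamental ideal. The map
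\[\pi_{4m}G''(F)\to\pi_{4m}\KQ(F)\to\pi_{4m}\KQ[\eta^{-1}](F)=W(F)_{(p)}\]
is then the inclusion of this ideal. But $\partial x$ dies in $\pi_{d-1}G_i(F)$, and hence in $\pi_{d-1}\KQ(F)$. So $v=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
It suffices to prove the vanishing after localizing at each prime $p$. By periodicity, in (B) we may assume $0\le i\le3$. If all the connecting homomorphisms in (B) vanish at $p$, then every $\pi_*G_{i+1}(F)\to\pi_*G_i(F)$ is injective at $p$. In that case (A) holds at $p$ as well.

Suppose that $p=\operatorname{char}F$. Then $W(F)$, $S_1$ and $S_2$ vanish at $p$. By Geisser--Levine \cite{GL}, $H^a(F,\Z/p(n))=0$ for $a\neq n$. So the groups $H^a(F,\Z(n))$ have no $p$-torsion, and the homotopy groups of all the layers are torsion-free. The spectral sequence degenerates rationally by Lemma \ref{lem:weights}, whose proof for $\Phi(E)=E(F)$ applies at every prime. Hence it degenerates at $p$.

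Suppose that we are in the tame case. The target $\pi_{d-1}G_{i+1}(F)$ is zero if $d\le1$, or if $i=3$ and $d\le4$. In the remaining degrees, apply Theorem \ref{thm:lift} (B) and Proposition \ref{prop:glue} with $i'=i+1$. This completes the proof of (B).

It remains to prove (A) in the real case. The target $\pi_{d-1}G_4(F)$ is zero if $d\le4$. For $d\ge5$, apply Theorem \ref{thm:lift} (A) and Proposition \ref{prop:glue} with $(i,i')=(0,4)$.

The vanishing of $\partial$ means that $\alpha$ acts injectively on $\pi_*\kq(F)$. Since $\KQ=\kq[\alpha^{-1}]$, this is equivalent to the last assertion of (A). \qed

\section{Applications}

In this section spectra are no longer localized.

\begin{proof}[Proof of Theorem \ref{thm:formula}]
We have $\GW^{[w]}_n(F)=\pi_{n,0}(\Sigma^{2w,w}\KQ)(F)$. The spectrum $\Sigma^{2w,w}\KQ$ is the colimit of the spectra $\Sigma^{2j,j}\kq$ for $j\equiv w\bmod 4$, as $j\to-\infty$. By Theorem \ref{thm:main} (A), the transition maps are injective on homotopy groups over $F$. So the successive quotients are the groups
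\[\pi_{n,0}(\Sigma^{2j,j}\kq/\alpha)(F)=\pi_{n-j}(\kq/\alpha)_j(F).\]
They vanish for $j>n$ by connectivity. They vanish for $j\ll0$ because $\Z(j)=0$ for $j<0$. So the filtration is finite.

Under the hypothesis of Theorem \ref{thm:main} (B), each quotient is filtered by the groups $\pi_{n-j}(S_i)_j(F)$ for $0\le i\le 3$. By Theorem \ref{thm:Ba}, the layer $S_0$ gives $H^{2j-n}(F,\Z(j))$ if $j<n$, and $K^{MW}_n(F)$ if $j=n$. For $j<n$, the layers $S_1$ and $S_2$ give $\Kb_{2j+1-n}(F)$ and $\Kb_{2j+2-n}(F)$. The layer $S_3$ gives $H^{2j+4-n}(F,\Z(j+2))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MW}]
(a) The symbol map is the composite
\[K^{MW}_n(F)=\pi_0\mathbf 1_n(F)\xrightarrow{\ \cong\ }\pi_0\kq_n(F)\to\pi_0\KQ_n(F),\]
and the last map is injective by Theorem \ref{thm:main} (A).

(b) After inverting the exponential characteristic, the kernel of $\pi_1\mathbf 1_n(F)\to\pi_1\kq_n(F)$ is $K^M_{n+2}(F)/24$, cf.\ \cite{RSO} and \cite[Theorem 2.5]{Ro}. By Theorem \ref{thm:main} (A), the group $\pi_1\kq_n(F)$ embeds into $\GW^{[n]}_{n+1}(F)$.
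\end{proof}

\begin{remark}
The sections of a homotopy sheaf over an essentially smooth local $k$-algebra embed into its sections over the fraction field, cf.\ \cite{Mo2}. So Theorem \ref{thm:main}, and the injectivity of the symbol map on unramified Milnor--Witt $K$-theory, hold for such local rings as well.
\end{remark}

\end{document}
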